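\documentclass[a4paper,reqno]{amsart}
\usepackage{a4wide,amssymb,mathtools}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\grad}{grad}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[The biharmonic map heat flow above dimension four]{Long-time behaviour and blow-up
of the biharmonic map heat flow into manifolds of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

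\begin{document}

\begin{abstract}
The biharmonic map heat flow is the gradient flow of the squared norm of the tension field.
For targets of nonpositive curvature, Lamm proved global existence and subconvergence to a
harmonic map up to the critical domain dimension $m=4$.

We study the supercritical dimensions. A new monotonicity formula shows that Lamm's theorem
holds for all $m\le 9$, with no smallness or symmetry assumption. We also prove that it is false
in all sufficiently large dimensions: there are smooth maps from a flat torus into a closed
manifold of negative curvature for which the flow blows up in finite time.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the fourth order parabolic equation
\begin{align}\label{eq:flow}
  \partial_t u = J_u\tau(u)\quad\text{on } M\times(0,T),\qquad u(\cdot,0)=u^0,
\end{align}
for maps $u(\cdot,t):M\to N$ between closed connected Riemannian manifolds.
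The domain has dimension $m$, the target has nonpositive sectional curvature, and $u^0$ is smooth.
Here $\tau(u)=\operatorname{tr}\nabla du$ is the \emph{tension field}, and
\begin{align}\label{eq:J}
  J_u\phi = \nabla^*\nabla\phi-\sum_{i=1}^m R^N\big(\phi,du(e_i)\big)du(e_i)
\end{align}
is the \emph{Jacobi operator} on vector fields $\phi$ along $u$, with $(e_i)$ an orthonormal frame.
Our sign convention is such that $\la R^N(X,Y)Y,X\ra\le0$. Consider the Dirichlet energy and the bienergy,
\begin{align*}
  \cH(u)=\frac12\int_M|du|^2,\qquad \cF(u)=\frac12\int_M|\tau(u)|^2 .
\end{align*}
Equation \eqref{eq:flow} is the $L^2$-gradient flow of $\cF$, and is called the (intrinsic)
\emph{biharmonic map heat flow}.

By the theorem of Eells and Sampson \cite{ES}, the gradient flow of $\cH$ is globally smooth and
deforms $u^0$ into a harmonic map, in every dimension. Their proof uses the maximum principle,
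which is not available for \eqref{eq:flow}. Lamm \cite{Lamm} nevertheless obtained the same
conclusion for \eqref{eq:flow} if $m\le4$. This is the range suggested by scaling: $\cF$ is
scale invariant for $m=4$, and for $m\ge5$ a bound on $\cF$ gives no control on small scales.
It has remained open whether the fourth order Eells--Sampson theorem holds in every dimension,
and even whether it holds in a single dimension above four.
We answer the first question negatively and the second one positively.

\subsection{Description of the approach}
We start from the idea behind Osberger's analysis \cite{Osb} of a Lagrangian scheme for the DLSS
and thin-film equations, which builds on \cite{DM,MMS}. There, the functional driving the fourth
order flow is the dissipation of a convex entropy along its own gradient flow. The velocity is then
the Hessian of the entropy applied to its gradient, and decay estimates need nothing but a lower
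bound on that Hessian. Equation \eqref{eq:flow} has the same structure:
\begin{align}\label{eq:structure}
  \cF=\tfrac12\|\grad\cH\|^2,\qquad \partial_tu=-\Hess\cH\,\grad\cH,\qquad \Hess\cH=J_u\ge0 .
\end{align}
We use \eqref{eq:structure} in two ways.
\begin{enumerate}
\item The gradient $-\tau$ solves the linear equation $\nabla_t\tau=-J_u^2\tau$, and the convexity
of $\cH$ can be localized. This yields a weighted estimate for $\tau$ in which the map $u$ does not
appear. For $m\le9$, a suitable weight gives a bound that is subcritical with respect to scaling.
\item Along a prescribed family of maps, the Hessian of $\cH$ can be increased without changing
its gradient, by concentrating negative curvature on the image. In large dimensions, this freedom
suffices to turn a prescribed collapsing family into a solution.
\end{enumerate}

\subsection{Related results}
Jiang \cite{Jiang} showed that the stationary solutions of \eqref{eq:flow} are harmonic under our
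assumptions. The closest earlier work is \cite{Lamm}, where the dissipation of $\cH$ along
\eqref{eq:flow} is already used. In higher dimensions, Moser \cite{Moser} constructed weak solutions
of a biharmonic map heat flow for $m\le8$, and Wang \cite{Wang} proved well-posedness for data that
are small in BMO. Liu and Yin \cite{LY} obtained finite-time blow-up for the extrinsic flow in
dimension four, by a topological argument that does not apply to targets of nonpositive curvature.
We know of no earlier result that decides between global smoothness and blow-up for
\eqref{eq:flow} with such targets and large data in any dimension $m\ge5$.

\subsection{Main results}
\begin{thm}\label{thm:global}
Let $m\le9$. For every smooth $u^0:M\to N$, the solution of \eqref{eq:flow} exists and is smooth for
all $t\ge0$, and each of its derivatives is bounded uniformly in time. Every sequence $t_j\to\infty$
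has a subsequence along which $u(t_j)$ converges in $C^\infty$ to a harmonic map $u^\infty$ homotopic to $u^0$.
\end{thm}

As in \cite{Osb}, strict convexity turns into an exponential rate.

\begin{cor}\label{cor:rate}
Suppose that the lowest eigenvalue $\mu$ of $J_{u^\infty}$ is positive for one of these limits.
This is the case if $N$ has negative curvature and $du^\infty$ has rank at least two somewhere.
Then $u(t)\to u^\infty$ in $C^\infty$, and $\cF(u(t))\le C_\nu e^{-2\nu^2t}$ for every $\nu\in(0,\mu)$.
\end{cor}

Some restriction on the dimension is necessary.

\begin{thm}\label{thm:blowup}
There are an integer $m_0$ and a closed manifold $N$ of negative sectional curvature with the
following property. For every $m\ge m_0$, there is a smooth null-homotopic map $u^0$ from a flat
torus $\T^m$ to $N$ whose solution of \eqref{eq:flow} has a finite maximal existence time $T$, and
\begin{align*}
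  c\,(T-t)^{-1/4}\le\max_{\T^m}|du(\cdot,t)|\le C\,(T-t)^{-1/4}\qquad\text{for } 0\le t<T,
\end{align*}
with positive constants $c$ and $C$.
\end{thm}

We do not determine the first dimension in which blow-up occurs. The proof gives a very large $m_0$
and a target of still larger dimension, and the range $10\le m<m_0$ remains open.

Several tools are borrowed from other settings. Conjugation of higher order operators by
exponential weights is due to Davies \cite{Davies}, and our lower bound for a squared operator
follows the usual proof of Rellich's inequality, see \cite{DH}. Weighted positivity of $\Delta^2$
in a limited range of dimensions was discovered by Maz'ya, see \cite{Mazya}.
The plan of solving the conservation laws first and building the nonlinearity around the solution
afterwards is Tao's \cite{Tao}. For wave maps, negatively curved targets with self-similar
singularities appear in \cite{CST,DG}. The transfer of a self-similar solution to other data is a
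version of the finite-codimension stability argument, compare \cite{CRS}.

\subsection{Structure of the paper}
Section \ref{sec:structure} derives the global and the localized consequences of \eqref{eq:structure}.
Section \ref{sec:low} contains the proofs of Theorem \ref{thm:global} and Corollary \ref{cor:rate}.
Theorem \ref{thm:blowup} is proved in Section \ref{sec:high}.

\section{Structural properties --- global vs.\ local}\label{sec:structure}

We abbreviate $\tau=\tau(u)$ and $J=J_u$, write $\|\cdot\|$ for the $L^2$-norm, and put $\Delta=\dv\nabla$.

\subsection{Structural properties of equation \eqref{eq:flow}}
The operator $J$ is symmetric, and $\nabla_s\tau(u_s)=-J\partial_su_s$ for every smooth family of
maps $u_s$. Hence solutions of \eqref{eq:flow} satisfy
\begin{align}\label{eq:dissipation}
  \nabla_t\tau=-J^2\tau,\qquad
  \frac{\dd}{\dd t}\cH=-\int_M\la J\tau,\tau\ra\le0,\qquad
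  \frac{\dd}{\dd t}\cF=-\|J\tau\|^2 .
\end{align}
Since $\|\tau\|^2=-\int\la\nabla\tau,du\ra$ and $\|\nabla\tau\|^2\le\|\tau\|\|J\tau\|$, we have
$\|\tau\|^3\le2\cH(u^0)\|J\tau\|$. Inserting this into the last identity and integrating, we get
\begin{align}\label{eq:Fdecay}
  \cF(u(t))\le\frac{\cH(u^0)}{2\sqrt t}.
\end{align}

After an isometric embedding of $N$ into a Euclidean space, or in a chart of $N$, the flow is a semilinear system
\begin{align}\label{eq:semilinear}
  \partial_tu+\Delta^2u=\cN(u).
\end{align}
Here $\cN(u)$ is a finite sum of terms $a(x,u)\nabla^{k_1}u\cdots\nabla^{k_p}u$ with smooth
coefficients, $1\le k_i\le3$ and $\sum k_i\le4$. On a flat domain, $\sum k_i=4$ and $a=a(u)$.
We use the following standard facts from parabolic theory, see \cite{Sol} for the linear estimates.
\begin{enumerate}
\item[(P1)] Let $p>m+4$. The $L^p$-norms of $v$ and $(\partial_t+\Delta^2)v$ on $B_1\times(-1,0)$ control
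the $C^{3,\lambda}(B_{1/2})$-norm of $v(\cdot,t)$ for $-\frac12\le t\le0$, with some $\lambda>0$.
The constant is uniform for uniformly equivalent metrics bounded in $C^\infty$.
\item[(P2)] A solution of \eqref{eq:semilinear} that is bounded in $C^3$ with respect to $x$ is smooth after the
initial time. Away from that time, all its derivatives are bounded in terms of the $C^3$-bound.
\item[(P3)] Problem \eqref{eq:flow} has a unique maximal smooth solution, and this solution is global if it
stays bounded in $C^3$.
\end{enumerate}

\subsection{Localized dissipation}
The curvature term in \eqref{eq:J} has a pointwise sign. Therefore
\begin{align}\label{eq:localconvex}
  \int_M\la J\phi,q\phi\ra\ge\int_M q|\nabla\phi|^2-\frac12\int_M\Delta q\,|\phi|^2
\end{align}
for every smooth function $q\ge0$. This is the only information on the target that enters the next lemma.

\begin{lem}\label{lem:weight}
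For every smooth function $\psi(x,t)$, smooth solutions of \eqref{eq:flow} satisfy
\begin{align*}
  \frac12\frac{\dd}{\dd t}\int_Me^{2\psi}|\tau|^2\le\int_M\big(\partial_t\psi-\cG[\psi]\big)e^{2\psi}|\tau|^2,
\end{align*}
where $\cG[\psi]:=(\Delta\psi)^2+2\nabla\psi\cdot\nabla\Delta\psi-2\Delta|\nabla\psi|^2-8|\nabla\psi|^4$.
\end{lem}
\begin{proof}
Put $\phi=e^\psi\tau$, $A_+=J-|\nabla\psi|^2$ and $A_-=2\nabla_{\nabla\psi}+\Delta\psi$. Then
$e^{\pm\psi}Je^{\mp\psi}=A_+\pm A_-$, and \eqref{eq:dissipation} gives
\begin{align*}
  \frac12\frac{\dd}{\dd t}\|\phi\|^2-\int\partial_t\psi\,|\phi|^2
  =-\int\la J\tau,J(e^{2\psi}\tau)\ra=-\|A_+\phi\|^2+\|A_-\phi\|^2 .
\end{align*}
An integration by parts shows that
\begin{align*}
  \|A_-\phi\|^2=4\int|\nabla_{\nabla\psi}\phi|^2-\int\big((\Delta\psi)^2+2\nabla\psi\cdot\nabla\Delta\psi\big)|\phi|^2 .
\end{align*}
For the other term, use \eqref{eq:localconvex} with $q=2|\nabla\psi|^2$:
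\begin{align*}
  \|A_+\phi\|^2\ge2\int\la A_+\phi,q\phi\ra-\|q\phi\|^2
  \ge4\int|\nabla\psi|^2|\nabla\phi|^2-\int\big(2\Delta|\nabla\psi|^2+8|\nabla\psi|^4\big)|\phi|^2 .
\end{align*}
The claim follows from $|\nabla_{\nabla\psi}\phi|\le|\nabla\psi||\nabla\phi|$.
\end{proof}

\section{Analysis of the flow --- the case $m\le9$}\label{sec:low}

A solution on $M$ is also a solution on $M\times\T^{9-m}$. For the a priori estimates we may
therefore assume that $m=9$. Let $u$ be the maximal solution, defined on $[0,T)$ with $T\le\infty$.

\subsection{A subcritical bound for the tension field}
In dimension nine, the scale invariant quantity is $r^{-5}\int_{B_r}|\tau|^2$. We show that it decays as $r\to0$.

\begin{prp}\label{prp:morrey}
There are $\kappa\in(0,\frac12]$ and $C=C(M)$ such that for all $x_0\in M$, $r\in(0,1]$ and $t_1\in(0,T)$,
\begin{align*}
  \int_{B_r(x_0)}|\tau(\cdot,t_1)|^2\le C\,r^{5+2\kappa}\,\min\{t_1,1\}^{-(5+2\kappa)/4}\,\cF(u^0).
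\end{align*}
\end{prp}
\begin{proof}
Fix $\iota>0$ less than half the injectivity radius of $M$. Let $\varrho\le\dist(\cdot,x_0)^2$ be a smooth
function which equals $\dist(\cdot,x_0)^2$ on $B_\iota(x_0)$ and is at least $\iota^2$ elsewhere, with
derivatives bounded uniformly in $x_0$. For $t_0:=\max\{t_1-1,0\}\le t\le t_1$ define
\begin{align*}
  \psi=-3\log(\varrho+R^2)+\big(\tfrac72-\kappa\big)\log R,\qquad R^4=r^4+1968\,(t_1-t),\qquad z=\frac{\varrho}{\varrho+R^2}.
\end{align*}
Since $\partial_t\log R=-492R^{-4}$, we have
\begin{align}\label{eq:psit}
  -\partial_t\psi=492R^{-4}\big(6z-\tfrac52-\kappa\big).
\end{align}
Suppose first that the metric is Euclidean and $\varrho=|x|^2$. Then
\begin{align*}
  |\nabla\psi|^2&=36R^{-2}z(1-z),&
  \nabla\psi\cdot\nabla\Delta\psi&=-72R^{-4}z(1-z)^2(11-4z),\\
  \Delta\psi&=-6R^{-2}(1-z)(9-2z),&
  \Delta|\nabla\psi|^2&=36R^{-4}(1-z)^2(18-52z+24z^2).
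\end{align*}
Consequently $\cG[\psi]-\partial_t\psi=R^{-4}\big(36P(z)-492\kappa\big)$, where
\begin{align*}
  P(z)=(1-z)^2(45+24z-316z^2)+82\big(z-\tfrac5{12}\big).
\end{align*}
In terms of $y=z-\frac5{12}\in[-\frac5{12},\frac7{12}]$, this polynomial reads
\begin{align*}
  P=\frac{245}{5184}+\frac{43}{108}\,y+\Big(\frac{1031}6+\frac{388}3\,y-316y^2\Big)y^2 .
\end{align*}
The bracket is concave and exceeds $63$ at both endpoints. Hence
$P\ge\frac{245}{5184}-\frac1{252}\big(\frac{43}{108}\big)^2>\frac1{36}$ for $z\in[0,1]$.
With $\kappa=10^{-3}$ we obtain $\cG[\psi]-\partial_t\psi\ge\frac12R^{-4}$.

For a general metric, we have $|\nabla\varrho|^2=4\varrho$, $\Delta\varrho=18+O(\varrho)$ and
$\nabla\Delta\varrho=O(\sqrt\varrho)$ on $B_\iota(x_0)$. The $k$-th derivative of $\psi$ with respect to
$\varrho$ is $O((\varrho+R^2)^{-k})$. So $\cG[\psi]$ differs there from the Euclidean expression by $O(R^{-2})$.
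Outside $B_\iota(x_0)$, the function $\cG[\psi]$ is bounded, and \eqref{eq:psit} is positive for small $R$.
Altogether, $\cG[\psi]-\partial_t\psi\ge-C(M)$ on $M\times[t_0,t_1]$.

Lemma \ref{lem:weight} now bounds $\int e^{2\psi}|\tau|^2$ at time $t_1$ by a constant times its value at $t_0$.
At time $t_1$ we have $e^{2\psi}\ge2^{-6}r^{-5-2\kappa}$ on $B_r(x_0)$. At time $t_0$ we have
$e^{2\psi}\le R(t_0)^{-5-2\kappa}$ and $\cF(u(t_0))\le\cF(u^0)$. This proves the estimate.
\end{proof}

\begin{lem}\label{lem:gradient}
Fix $t_*\in(0,T)$. If $|du|\le\Lambda$ and $|\tau|\le\Lambda^2$ on $M$ at some time $t\ge t_*$, with $\Lambda\ge1$, then
$|du|^2\le C\Lambda^{2-\kappa/2}$ at that time. The constant depends only on $M$, $u^0$ and $t_*$.
\end{lem}
\begin{proof}
Bochner's formula, the curvature assumption and $\la\nabla\tau,du\ra=\dv\la\tau,du\ra-|\tau|^2$ yield
\begin{align*}
  (1-\Delta)|du|^2\le-2\dv\la\tau,du\ra+2|\tau|^2+C|du|^2 .
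\end{align*}
Let $d=\dist(\cdot,x)$. The Green function of $1-\Delta$ with pole $x$ is positive and $O(d^{-7})$, and its
gradient is $O(d^{-8})$. Thus
\begin{align*}
  |du(x)|^2\le C\Lambda\int|\tau|\,d^{-8}+C\int|\tau|^2d^{-7}+C\int|du|^2d^{-7}.
\end{align*}
Split the first two integrals at $d=\rho:=\Lambda^{-1-\kappa/2}$. Use the pointwise bound inside, and
Proposition \ref{prp:morrey} on dyadic annuli outside. This gives
\begin{align*}
  \int|\tau|\,d^{-8}\le C(\Lambda^2\rho+\rho^{\kappa-1})\le C\Lambda^{1-\kappa/2},\qquad
  \int|\tau|^2d^{-7}\le C(\Lambda^4\rho^2+\rho^{2\kappa-2})\le C\Lambda^{2-\kappa}.
\end{align*}
Splitting the third integral at $d=\Lambda^{-2/9}$ and using $\cH(u)\le\cH(u^0)$ bounds it by $C\Lambda^{2-4/9}$.
\end{proof}

\subsection{Global existence and convergence to equilibrium}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Embed $N$ isometrically in a Euclidean space, and put
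\begin{align*}
  \Lambda(t)=\max_{x\in M}\sum_{k=1}^3|\nabla^ku(x,t)|^{1/k}.
\end{align*}
Suppose that $\Lambda$ is unbounded on $[0,T)$. Then there are $t_j\to T$ with
$\Lambda_j:=\Lambda(t_j)=\max_{[0,t_j]}\Lambda\to\infty$. Let $x_j$ be a point at which the maximum
defining $\Lambda(t_j)$ is attained, and set
\begin{align*}
  v_j(x,t)=u\big(\exp_{x_j}(x/\Lambda_j),\,t_j+t/\Lambda_j^4\big)\qquad\text{on }B_1\times(-1,0].
\end{align*}
The rescaled metrics converge smoothly to the Euclidean one. By \eqref{eq:semilinear}, both $v_j$ and
$(\partial_t+\Delta^2)v_j$ are uniformly bounded. So $v_j(\cdot,0)$ is bounded in $C^{3,\lambda}(B_{1/2})$ by (P1).

Lemma \ref{lem:gradient}, applied with a fixed multiple of $\Lambda_j$, shows that $\nabla v_j(\cdot,0)\to0$
uniformly. By interpolation, the second and third derivatives tend to zero as well. This contradicts
$\sum_{k=1}^3|\nabla^kv_j(0,0)|^{1/k}=1$.

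Hence $\Lambda$ is bounded. By (P2) and (P3), $T=\infty$ and all derivatives are bounded.
The orbit is therefore precompact in $C^\infty$, and its limit points are harmonic by \eqref{eq:Fdecay}.
They are homotopic to $u^0$, since the convergence is uniform.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rate}]
If $J_{u^\infty}\phi=0$ with $\phi\ne0$, then $\phi$ is parallel and the curvature term in
$\la J_{u^\infty}\phi,\phi\ra$ vanishes. In negative curvature this forces
$du^\infty(TM)\subset\R\phi$, which proves the criterion for $\mu>0$.

Let $0<\nu<\mu$. The lowest eigenvalue of $J_u$ depends continuously on $u\in C^2$. By the uniform bounds,
there is $\eta>0$ such that it is at least $\nu$ whenever $\|u(t)-u^\infty\|\le\eta$.
At such times $\|\partial_tu\|=\|J\tau\|\ge\nu\|\tau\|$, and so by \eqref{eq:dissipation}
\begin{align*}
  \frac{\dd}{\dd t}\cF\le-2\nu^2\cF,\qquad \nu\|\partial_tu\|\le-\frac{\dd}{\dd t}\|\tau\| .
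\end{align*}
Choose a time at which $\|u-u^\infty\|+\nu^{-1}\|\tau\|<\eta$. By the second inequality, the solution
stays in the $\eta$-neighbourhood from then on and has finite length in $L^2$. Both assertions follow.
\end{proof}

\section{Analysis of singularities --- the case of large dimension}\label{sec:high}

We look for a solution on $\R^m\times(-\infty,0)$ of the form
\begin{align}\label{eq:selfsimilar}
  u_*(x,t)=U\big(x/R(t)\big),\qquad R(t)^4=-4\gamma m^2t,\qquad \gamma:=40 .
\end{align}
With $r=|x|$ and $D=r\partial_r$, equation \eqref{eq:flow} becomes
\begin{align}\label{eq:profile}
  \gamma\,DU=m^{-2}J_U\tau(U).
\end{align}
We first construct $U$ and then the target. In this section we use the notation
\begin{align*}
  \theta=\frac xr,\qquad\sigma=r^{-4},\qquad\omega=\frac1{1+r^4},\qquad z=r^2\sqrt\omega ,
\end{align*}
so that $\omega=1-z^2$, $\sigma=\omega/z^2$, $Dz=2z\omega$ and $D=-4\sigma\partial_\sigma$.

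Let $\B$ be the closed ball obtained by adding the sphere $\{\sigma=0\}$ to $\R^m$, with $(\sigma,\theta)$ as
coordinates near the boundary. The radial smooth functions on $\B$ are exactly the smooth functions of
$z\in[0,1]$, and a prime denotes $\partial_z$. The operators $\omega^{-k/4}\nabla^k$ and $\omega^{-1}D$ have
smooth coefficients on $\B$.

Put $L=m^{-2}\Delta^2+\gamma D$. Let $U:\B\to\R^n$ be smooth and equivariant under an orthogonal action of
$O(m)$. For $\eps\ge0$ define the radial functions
\begin{align*}
  S_\eps[U]=\big\la LU-2\eps^2m^{-2}\dv(|\nabla U|^2\nabla U),\,DU\big\ra,\qquad
  I[U]=\omega^{-3/2}\big\la LU,\,m^{-1}\Delta U\big\ra .
\end{align*}
Both $S_\eps[U]/(z\omega^2)$ and $I[U]$ belong to $C^\infty([0,1])$. We will see that $S_\eps[U]=0$ is
the part of \eqref{eq:profile} tangent to the image of $U$. The condition $I[U]>0$ will allow us to
satisfy the normal part by adding negative curvature.

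\begin{prp}\label{prp:profile}
There is $c_0>0$ with the following property. For every sufficiently large $m\equiv1\pmod 3$ and all
$0<\eps\le\eps(m)$, there is a smooth equivariant embedding $U:\B\to\R^{n(m)}$ with
\begin{align*}
  S_\eps[U]=0,\qquad I[U]\ge c_0,\qquad\|U\|_{C^4(\B)}\le C(m).
\end{align*}
\end{prp}

\subsection{The profile in the limit $m\to\infty$}
Let $Y_k(\theta)$ be the vector formed by an orthonormal basis of the spherical harmonics of degree $k$,
scaled so that $|Y_k|\equiv1$. In particular $Y_0=1$ and $Y_1=\theta$. Our ansatz is
\begin{align}\label{eq:ansatz}
  U_q=\big(q(z),\ z,\ f_1Y_1,\ f_\ell Y_\ell\big),\qquad
  f_1=\sqrt z\,e^{-\gamma z^2/4},\qquad f_\ell=\ell^{-7/4}g(\ell^2\sigma).
\end{align}
Here $g\in C_c^\infty(\R)$ is fixed, with $g(s)=1+s/(8\gamma)$ near $s=0$. The integer $\ell\ge2$ and the
function $q\in C^\infty([0,1])$ are still to be chosen. Since $f_1Y_1=\omega^{1/4}e^{-\gamma z^2/4}x$, the map $U_q$
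is smooth on $\B$. Its second and third components already form an embedding.

On the coefficient $f(r)$ of a component $fY_k$, the operators $m^{-1}\Delta$ and $L$ act as
\begin{equation}\label{eq:radial}
\begin{split}
  m^{-1}\Delta&=r^{-2}(D-k)\Big(1+\frac{D+k-2}m\Big),\\
  L&=\sigma(D-k-2)(D-k)\Big(1+\frac{D+k-4}m\Big)\Big(1+\frac{D+k-2}m\Big)+\gamma D .
\end{split}
\end{equation}
Thus $S_0[U_q]/(z\omega^2)$ and $I[U_q]$ are polynomials in $1/m$ with coefficients in $C^\infty([0,1])$.
Write $L_k=\sigma(D-k-2)(D-k)+\gamma D$. The limits $S^\infty[q]$ of $S_0[U_q]$ and $I^\infty[q]$ of $I[U_q]$ satisfy
\begin{align}
  S^\infty[q]&=Dq\,L_0q+S^*,\qquad S^*:=Dz\,L_0z+Df_1\,L_1f_1+Df_\ell\,L_\ell f_\ell,\label{eq:Sinf}\\
  z\omega\,I^\infty[q]&=S^\infty[q]-f_1L_1f_1-\ell f_\ell L_\ell f_\ell .\label{eq:Iinf}
\end{align}

\begin{lem}\label{lem:limit}
There are $\ell$, $c_0>0$ and functions $q_\delta$, $0\le\delta\le1$, such that
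\begin{align*}
  S^\infty[q_\delta]=\delta z^2\omega^5,\qquad I^\infty[q_\delta]\ge3c_0 .
\end{align*}
The $q_\delta$ are bounded in $C^\infty([0,1])$, and $q_\delta'$ has a positive lower bound independent of $\delta$.
\end{lem}
\begin{proof}
From $Df_1=\omega(1-\gamma z^2)f_1$ one computes
\begin{align*}
  \frac{L_1f_1}{\omega f_1}&=5z^2-2+\gamma(-1+12z^2-10z^4)-\gamma^2z^4(2-z^2)\\
  &\le3-\gamma+12\gamma z^2-(\gamma z^2)^2\le39-\gamma=-1 .
\end{align*}
Hence $-f_1L_1f_1\ge e^{-20}z\omega$.

On the support of $f_\ell$ we have $\sigma=O(\ell^{-2})$, so that $\sigma$ is comparable to $z\omega$. There,
$f_\ell=O(\ell^{-7/4})$ and $L_\ell f_\ell=O(\ell^{1/4}\sigma)$. This gives
$|\ell f_\ell L_\ell f_\ell|\le C\ell^{-1/2}z\omega$. Moreover, at $\sigma=0$,
\begin{align*}
  \sigma^{-1}Df_\ell=-\frac{\ell^{1/4}}{2\gamma},\qquad
  \sigma^{-1}L_\ell f_\ell=\ell^{1/4}\Big(\frac12+\frac2\ell\Big).
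\end{align*}
We can therefore fix $\ell$ so large that
\begin{align}\label{eq:choice}
  -f_1L_1f_1-\ell f_\ell L_\ell f_\ell\ge\tfrac12e^{-20}z\omega,\qquad
  a:=-\sigma^{-2}S^*\big|_{\sigma=0}>0 .
\end{align}

It remains to solve $Dq\,L_0q=G_\delta:=\delta z^2\omega^5-S^*$. With $\xi=r^2$ and $Dq=\xi\sqrt\Pi$, this is the linear equation
$\xi\,\partial_\xi\Pi+\gamma\xi^2\Pi=G_\delta$. We take
\begin{align*}
  \Pi(\xi)=e^{-\gamma\xi^2/2}\Big(C_*+\int_0^\xi e^{\gamma s^2/2}\,\frac{G_\delta(s)}s\dd s\Big),
\end{align*}
which is smooth for $\xi\in[0,\infty)$. Since $G_\delta\ge G_0$, and $G_0>0$ for large $\xi$, a single large
constant $C_*$ makes $\Pi$ positive for all $\delta$.

Near infinity the equation reads $\gamma\Pi-2\sigma^2\partial_\sigma\Pi=\sigma G_\delta$. In the variable $1/\sigma$ it is
damped, so $\Pi$ is bounded as $\sigma\to0$. The derivative $\partial_\sigma^k\Pi$ solves an equation of the same
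type, with coefficient $\gamma-4k\sigma$ and a right-hand side involving only lower derivatives.
By induction, $\Pi$ is smooth up to $\sigma=0$. Comparing Taylor coefficients gives $\Pi=(a/\gamma)\sigma^3+O(\sigma^4)$.

Hence $\Pi/\omega^3$ is smooth and positive on $[0,1]$, and it is affine in $\delta$. Define $q_\delta$ by $q_\delta(0)=0$ and
$q_\delta'=\frac12(\Pi/\omega^3)^{1/2}$. By \eqref{eq:Iinf} and \eqref{eq:choice}, the claim holds with $c_0=e^{-20}/6$.
\end{proof}

\subsection{The profile in finite dimension}
The positive error $\delta z^2\omega^5$ was left on purpose. We remove it, together with the errors caused by
$1/m$ and $\eps$, by bending the first coordinate axis into a plane curve, in the spirit of Nash's spirals \cite{Nash}.

\begin{proof}[Proof of Proposition \ref{prp:profile}]
The parameters are chosen in the order $\delta$, $m$, $\eps$. The value of $\delta\in(0,1]$ is determined in Step 5.

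\emph{Step 1: vanishing at the endpoints.} Consider
\begin{align*}
  q=q_\delta+a_0z^2\omega^4+z^3(a_1\omega+a_2\omega^2+a_3\omega^3).
\end{align*}
We impose four conditions on $\widehat S:=S_\eps[U_q]/(z\omega^2)$, namely
$\widehat S(0)=\widehat S(1)=\widehat S'(1)=\widehat S''(1)=0$. They hold for $m=\infty$, $\eps=0$ and $a_i=0$.
By \eqref{eq:Sinf}, the derivative of $S^\infty$ in a direction $\chi$ is $D\chi\,L_0q_\delta+Dq_\delta\,L_0\chi$.

At $z=0$, the derivative of $\widehat S$ is $16q_\delta'(0)\ne0$ with respect to $a_0$, and zero with respect to the
other parameters. If $\chi$ vanishes to exact order $i\ge1$ at $z=1$, the derivative of $S^\infty$ equals
$2\gamma Dq_\delta D\chi+O(\omega^{i+2})$. The derivative of $\widehat S$ then vanishes to exact order $i-1$.
So the Jacobian of the four conditions is triangular and invertible.

Apply the implicit function theorem first in $1/m$, and then in $\eps$ for fixed $m$. For large $m$ and
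$\eps\le\eps(m)$, we obtain $q$ with
\begin{align}\label{eq:s}
  S_\eps[U_q]=z^2\omega^5s,\qquad s\in C^\infty([0,1]).
\end{align}
If $\eps(m)$ is small enough, then uniformly in $\eps\le\eps(m)$,
\begin{align}\label{eq:conv}
  q\to q_\delta\ \text{ in }C^4,\qquad s\to\delta\ \text{ in }C^2\qquad\text{as }m\to\infty .
\end{align}

\emph{Step 2: removal of a resonance.} Let $j=(m-4)/3$, which is a large integer. We arrange that the
coefficient of $\sigma^{j+1}$ in the Taylor series of $S_\eps[U_q]$ at $\sigma=0$ vanishes. To this end, add
$A\sigma^j\chi(\sigma/\eta)$ to $q$, where $\chi\in C_c^\infty(\R)$ equals one near zero. Near $\sigma=0$, this changes $S_\eps[U_q]$ by
\begin{align*}
  -8\gamma jA\,\sigma^jDq+O(\sigma^{j+2}),
\end{align*}
because all terms other than $\gamma(Dq)^2$ carry an additional factor $\sigma$.
As $Dq$ vanishes to exact order one, a suitable $A$, independent of $\eta$, cancels the coefficient.
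The added function tends to zero in $C^{j-1}$ as $\eta\to0$. The $C^2$-norm of $s$ involves only a
fixed number of derivatives of $q$, so \eqref{eq:s} and \eqref{eq:conv} are preserved for small $\eta$.
In particular, $I[U_q]\ge2c_0$ for large $m$.

\emph{Step 3: bending.} Let $b\in C^\infty([0,1])$ be positive. Define $U$ by replacing the component $q$ in
\eqref{eq:ansatz} by the curve $\Gamma:[0,1]\to\mathbb C=\R^2$ with
\begin{align*}
  \Gamma'=q'e^{i\vartheta},\qquad\vartheta'=\frac{\sqrt{mb}}{4q'},\qquad\Gamma(0)=0,\quad\vartheta(0)=0 .
\end{align*}
The products $\la\partial_iU,\partial_kU\ra$ are unchanged. The $\eps^2$-term in $S_\eps$ depends only on these
products and their derivatives, so it is unchanged as well.

Put $p=Dq$, $V=D\Gamma=pe^{i\vartheta}$ and $K=p^2(D\vartheta)^2=mz^4\omega^4b$. Then
\begin{gather*}
  r^4\Delta^2\Gamma=D^3V+(2m-8)D^2V+(m^2-10m+20)DV-2(m-2)(m-4)V,\\
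  \la V,DV\ra=pDp,\qquad\la V,D^2V\ra=pD^2p-K,\qquad\la V,D^3V\ra=pD^3p-\tfrac32DK .
\end{gather*}
It follows that
\begin{align}\label{eq:K}
  S_\eps[U]=S_\eps[U_q]-m^{-2}\sigma\big(\tfrac32DK+(2m-8)K\big).
\end{align}
By \eqref{eq:s}, the condition $S_\eps[U]=0$ is therefore equivalent to
\begin{align}\label{eq:b}
  \frac3m\,z\omega\,b'+k_mb=s,\qquad k_m:=2+\frac{4-36z^2}m .
\end{align}

\emph{Step 4: solution of \eqref{eq:b}.} Let $\Phi_t$ be the flow of $-z\omega\,\partial_z$ on $[0,1]$, that is,
$r^2\mapsto e^{-t}r^2$. A solution is
\begin{align*}
  b(z)=\int_0^\infty\exp\Big(-\int_0^tk_m\big(\Phi_{3t'/m}(z)\big)\dd t'\Big)\,s\big(\Phi_{3t/m}(z)\big)\dd t .
\end{align*}
The first two derivatives of $\Phi_t$ are $O(e^{Ct})$ on $[0,1]$. So \eqref{eq:conv} and dominated convergence show
that $b\to\delta/2$ in $C^2$ as $m\to\infty$. In particular $b>0$ for large $m$.

On compact subsets of $[0,1)$, each derivative of $\Phi_t$ is bounded uniformly in $t\ge0$. Hence $b$ is smooth
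on $[0,1)$. Near $z=1$, we use \eqref{eq:K} to write the equation as
\begin{align*}
  \sigma\partial_\sigma K-jK=-\frac{m^2}{6}\,\sigma^{-1}S_\eps[U_q].
\end{align*}
The right-hand side is smooth, and by Step 2 its Taylor series has no term $\sigma^j$. Therefore all solutions are
smooth at $\sigma=0$. Since $b$ is bounded, $K=O(\sigma^4)$, and so $b\in C^\infty([0,1])$.

\emph{Step 5: the sign of $I$.} In this step, the constants do not depend on $\delta$, $m$ or $\eps$, provided that $m$ is
large in terms of $\delta$. By Step 4, $\|\vartheta'\|_{C^2}=O(\sqrt{m\delta})$. By \eqref{eq:radial}, on radial functions,
\begin{align*}
  \omega^{-1/2}m^{-1}\Delta=P_1+m^{-1}P_2,\qquad\omega^{-1}L=Q_2+m^{-1}Q_3+m^{-2}Q_4 .
\end{align*}
Here $P_k$ and $Q_k$ are real differential operators in $z$ of order $k$, with smooth coefficients independent of $m$
and no term of order zero. Differentiating $\Gamma'=q'e^{i\vartheta}$ up to three times gives
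\begin{align*}
  e^{-i\vartheta}\omega^{-1/2}m^{-1}\Delta\Gamma&=\omega^{-1/2}m^{-1}\Delta q+i\,O\big(\sqrt{\delta/m}\big),\\
  e^{-i\vartheta}\omega^{-1}L\Gamma&=\omega^{-1}Lq+O(\delta)+i\,O\big(\sqrt{m\delta}\big),
\end{align*}
with real $O$-terms. Taking the scalar product, we find $I[U]=I[U_q]+O(\delta)$. For small $\delta$, this yields
$I[U]\ge c_0$. The $C^4$-bound on $U$ follows from the bounds on $q$ and $\vartheta'$.
\end{proof}

\subsection{Construction of the target}
From now on, $m=m_0$ is a fixed dimension to which Proposition \ref{prp:profile} applies.

\begin{prp}\label{prp:target}
There is a closed manifold $N$ of negative curvature, with universal cover $(\R^{n+1},h)$, and a smooth
embedding $U:\B\to\R^{n+1}$ that solves \eqref{eq:profile} with respect to $h$.
\end{prp}
\begin{proof}
Equip $\R^{n+1}=\{(Z,\rho):Z\in\R^n,\ \rho\in\R\}$ with the metric $h_\eps=d\rho^2+e^{2\eps\rho}|dZ|^2$ of constant curvature $-\eps^2$.
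Regard the map $U$ of Proposition \ref{prp:profile} as a map into the horosphere $\{\rho=0\}$, and put
$\Sigma=U(\B)$. With $\tau$ and $J$ computed in $h_\eps$, define the residual
\begin{align*}
  W=\gamma DU-m^{-2}J\tau .
\end{align*}

Maps into the horosphere satisfy $|\tau|^2=|\Delta U|^2+\eps^2|\nabla U|^4$. Since $-J\tau$ is the gradient of $\cF$,
compactly supported variations within the horosphere show that the horizontal part of $-J\tau$ is
$\Delta^2U-2\eps^2\dv(|\nabla U|^2\nabla U)$. Hence $\la W,DU\ra=S_\eps[U]=0$. The one-form $\la W,dU\ra$ is
$O(m)$-invariant, so it has no angular component. Thus $W$ is normal to $\Sigma$.

The quantities $\omega^{-1}W$, $\omega^{-1/2}\tau$ and $\omega^{-1/2}|dU|^2$ are smooth on $\B$, and the last one is positive.
The Christoffel symbols of $h_\eps$ and their derivatives are $O(\eps)$ along $\{\rho=0\}$. By the $C^4$-bound on $U$,
\begin{align*}
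  \omega^{-3/2}m^{-1}\la W,\tau\ra=I[U]+O(\eps).
\end{align*}
Fix $\eps>0$ so small that this is positive on $\B$. Then
\begin{align*}
  X=\frac{m\,W}{|dU|\,\la W,\tau\ra^{1/2}}
\end{align*}
is a smooth normal field on $\Sigma$ up to its boundary, because the powers of $\omega$ cancel.
Extend $\Sigma$ slightly beyond its boundary and use a tubular neighbourhood. This gives
$\zeta\in C_c^\infty(\R^{n+1})$ with $\zeta=0$ and $\nabla\zeta=X$ on $\Sigma$. For $\eta>0$ let
\begin{align*}
  \varphi=\eta\sqrt{\eta^2+\zeta^2}-\eta^2,\qquad\tilde h=e^{2\varphi}h_\eps .
\end{align*}

The function $\varphi$ has compact support, and it is a convex function of $\zeta$ with slope at most $\eta$ in modulus.
So $\Hess\varphi\ge-C\eta\,h_\eps$. For an $h_\eps$-orthonormal pair $e,e'$, the formula for conformal changes gives
\begin{align*}
  e^{2\varphi}\sec_{\tilde h}(e,e')
  &=-\eps^2-\Hess\varphi(e,e)-\Hess\varphi(e',e')+d\varphi(e)^2+d\varphi(e')^2-|d\varphi|^2\\
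  &\le-\eps^2+2C\eta .
\end{align*}
We fix $\eta$ so that this is negative.

On $\Sigma$ we have $\varphi=0$, $d\varphi=0$ and $\Hess\varphi=X\otimes X$. Therefore $h_\eps$ and $\tilde h$ induce the same
connection along $U$ and the same tension field. For $Y$ tangent to $\Sigma$ we have $\la X,Y\ra=0$, so the curvature
tensors are related by $\tilde R(\phi,Y)Y=R(\phi,Y)Y-|Y|^2\la X,\phi\ra X$. Consequently
\begin{align*}
  \tilde J\tau=J\tau+|dU|^2\la X,\tau\ra X=J\tau+m^2W=\gamma m^2DU,
\end{align*}
which is \eqref{eq:profile}.

Finally, closed hyperbolic manifolds exist in every dimension \cite{Borel}. Their fundamental groups are residually
finite by Malcev's theorem, so they have finite covers of arbitrarily large injectivity radius. Choose a closed quotient
of $(\R^{n+1},h_\eps)$ into which a ball containing $\Sigma\cup\operatorname{supp}\varphi$ embeds. Perform the conformal
change on the image of this ball, call the result $N$, and let $h$ be the lifted metric.
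\end{proof}

\subsection{Blow-up on the torus}
We work in the global chart $\R^{n+1}$ of the universal cover, where the flow has the form \eqref{eq:semilinear}.
Let $\T^m=\R^m/(8\mathbb Z)^m$, write $|x|$ for the distance to the origin, and put $d=|x|+|t|^{1/4}$.
Since $U$ is smooth on $\B$, the solution \eqref{eq:selfsimilar} satisfies $|\nabla^ku_*|\le C_kd^{-k}$.

Let $\bar u$ be the product of $u_*$ with a cutoff function that equals one for $|x|\le2$ and vanishes for $|x|\ge3$.
We regard $\bar u$ as a function on $\T^m\times(-t_0,0)$, and set
\begin{align*}
  \cP v=\partial_tv+\Delta^2v-\cN'(\bar u)v .
\end{align*}
In $\cN'(\bar u)v$, the coefficient of $\nabla^kv$ is $O(d^{k-4})$ for $0\le k\le3$.
For $\alpha\in(0,\frac12)$ and $\beta=\frac12-\alpha$, let $\mathcal X$ and $\mathcal Y$ be the Banach spaces of functions
on $\T^m\times(-t_0,0)$ with norms
\begin{align*}
  \|v\|_{\mathcal X}=\sup\sum_{k=0}^3d^{k-\alpha}|\nabla^kv|,\qquad
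  \|f\|_{\mathcal Y}=\operatorname*{ess\,sup}\,|t|^{\beta/4}d^{7/2}|f| .
\end{align*}

\begin{lem}\label{lem:inverse}
For a suitable $\alpha$ and all small $t_0$, the operator $\cP$ has a linear right inverse $\mathcal Y\to\mathcal X$,
in the sense of distributions, whose norm is bounded independently of $t_0$.
\end{lem}
\begin{proof}
Let $\|f\|_{\mathcal Y}\le1$. No initial condition is prescribed, which is what allows us to deal with unstable modes.

\emph{Step 1: the problem on $\R^m$.} Restrict $f$ to $\{|x|<2\}$ and extend it by zero to $\R^m\times(-1,0)$.
We solve $\partial_tw+\Delta^2w-\cN'(u_*)w=f$ there. In the variables $y=x|t|^{-1/4}$ and $s=-\log|t|$, this reads
\begin{align*}
  \partial_sw+\Delta^2w+\tfrac14y\cdot\nabla w=\mathcal Kw+\tilde f,\qquad
  |\tilde f|\le e^{-\alpha s/4}\la y\ra^{-7/2},
\end{align*}
where $\la y\ra=1+|y|$ and $\mathcal K$ does not depend on $s$. Let $\mathcal Z$ be the space of $C^3$-functions with finite norm
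$\sup\sum_{k\le3}\la y\ra^{k-1/2}|\nabla^kw|$. Then $\mathcal K$ maps $\mathcal Z$ boundedly to $\la y\ra^{-7/2}L^\infty$.

The free evolution is
\begin{align*}
  \cS_0(s)w(y)=\big(e^{-(1-e^{-s})\Delta^2}w\big)(e^{-s/4}y).
\end{align*}
The kernel of $e^{-\Delta^2}$ is a Schwartz function, so the convolution respects polynomial weights. Hence, on bounded
time intervals, $\cS_0(s)$ is bounded on $\mathcal Z$, and it maps $\la y\ra^{-7/2}L^\infty$ to
$\la y\ra^{-7/2}C^{3,1/2}$ with norm $O(s^{-7/8})$. The latter space embeds compactly in $\mathcal Z$.
Duhamel's formula thus defines the evolution $\cS(s)$ on $\mathcal Z$ that includes $\mathcal K$, and
$\cS(s)-\cS_0(s)$ is compact.

For $0<\lambda\le1$ and $k\ge1$ we have $\lambda^k\la\lambda y\ra^{1/2-k}\le\lambda^{1/2}\la y\ra^{1/2-k}$.
Taking $\lambda=e^{-s/4}$, and integrating the bound for $k=1$ to cover $k=0$, we get
\begin{align*}
  \big\|\cS_0(s)w-(\cS_0(s)w)(0)\big\|_{\mathcal Z}\le Ce^{-s/8}\|w\|_{\mathcal Z}\qquad\text{for all }s\ge0 .
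\end{align*}
So the essential spectral radius of $\cS:=\cS(1)$ is at most $e^{-1/8}$, and the spectrum outside this radius is discrete.
Choose $\alpha<\frac12$ such that $(m+5)\beta<4$ and the circle of radius $e^{-\alpha/4}$ does not meet the spectrum.
Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the inside and the outside of this circle.

At integer times, the equation becomes $w_{j+1}=\cS w_j+g_j$, with Duhamel terms $\|g_j\|_{\mathcal Z}\le Ce^{-\alpha j/4}$.
It is solved by
\begin{align*}
  w_j=\sum_{0\le i<j}\cS^{j-1-i}\Pi_-g_i-\sum_{i\ge j}\cS^{j-1-i}\Pi_+g_i .
\end{align*}
The corresponding solution satisfies $\|w(s)\|_{\mathcal Z}\le Ce^{-\alpha s/4}$. In the original variables,
\begin{align}\label{eq:w}
  |\nabla^kw|\le C|t|^{-\beta/4}d^{1/2-k}\quad(k\le3),\qquad
  |(\partial_t+\Delta^2)w|\le C|t|^{-\beta/4}d^{-7/2}.
\end{align}

\emph{Step 2: improvement of the weight.} We claim that $|\nabla^kw|\le Cd^{\alpha-k}$ for $k\le3$ and $|x|\le2$.
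For $|x|\le4|t|^{1/4}$, this is \eqref{eq:w}. Otherwise put $\rho=|x|/4$ and rescale the cylinder
$B_\rho(x)\times(t-\rho^4,t)$ to $B_1\times(-1,0)$. By \eqref{eq:w}, the rescaled function $\rho^{-\alpha}w$ and its image under
$\partial_t+\Delta^2$ are bounded by $C|t'|^{-\beta/4}$, where $t'$ is the new time. This bound lies in $L^{m+5}$,
and (P1) proves the claim.

\emph{Step 3: gluing.} Let $\chi$ be a cutoff function that equals one for $|x|\le1$ and is supported in $\{|x|<2\}$.
The error $f^\sharp=f-\cP(\chi w)$ is supported in $\{|x|\ge1\}$ and is $O(|t|^{-\beta/4})$.
Solve $(\partial_t+\Delta^2)w^\sharp=f^\sharp$ on $\T^m$ with $w^\sharp(-t_0)=0$. Then
\begin{align*}
  \|w^\sharp(t)\|_{C^3}\le C\int_{-t_0}^t(t-t')^{-3/4}|t'|^{-\beta/4}\dd t'\le Ct_0^{(1-\beta)/4}.
\end{align*}
The function $v=\chi w+(1-\chi(2x))w^\sharp$, with both cutoffs extended by zero to $\T^m$, depends linearly on $f$. It satisfies
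$\|v\|_{\mathcal X}\le C$ and $\|\cP v-f\|_{\mathcal Y}\le Ct_0^{(1-\beta)/4}$. For small $t_0$, a Neumann series gives the right inverse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
The map $u=\bar u+v$ solves \eqref{eq:semilinear} if and only if $\cP v=E+Q(v)$, where
\begin{align*}
  E=\cN(\bar u)-\partial_t\bar u-\Delta^2\bar u,\qquad Q(v)=\cN(\bar u+v)-\cN(\bar u)-\cN'(\bar u)v .
\end{align*}
The residual $E$ is bounded and supported in $\{2\le|x|\le3\}$, so $\|E\|_{\mathcal Y}\le Ct_0^{\beta/4}$.
Each term of $\cN$ contains four derivatives in total, and $d^{2\alpha-4}\le C|t|^{-\beta/4}d^{-7/2}$. Hence
\begin{align*}
  \|Q(v)-Q(\tilde v)\|_{\mathcal Y}\le C\big(\|v\|_{\mathcal X}+\|\tilde v\|_{\mathcal X}\big)\|v-\tilde v\|_{\mathcal X}
\end{align*}
on the unit ball of $\mathcal X$. For small $t_0$, Lemma \ref{lem:inverse} and the contraction principle provide a solution
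with $\|v\|_{\mathcal X}\le Ct_0^{\beta/4}$.

By (P2), $u$ is smooth on $\T^m\times(-t_0,0)$. It takes values in a compact subset of $\R^{n+1}$, and
$|\nabla u|\le C|t|^{-1/4}$. Since $\nabla U(0)\ne0$, we also have $|\nabla u(0,t)|\ge c|t|^{-1/4}$ if $t_0$ is small.

Project $u$ to $N$ and take its value at time $-t_0/2$ as $u^0$. This map factors through $\R^{n+1}$, so it is
null-homotopic. By uniqueness, the theorem holds for $m=m_0$ with $T=t_0/2$.
For $m>m_0$, extend $u$ so that it is independent of the additional variables.
\end{proof}

\end{document}
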